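\documentclass[10pt,oneside,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\Gamma}
\newcommand{\bG}{\mathbf G}
\newcommand{\Or}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\fB}{\mathfrak B}
\newcommand{\E}{\mathbb E}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Prime Points in Thin Orbits]{Prime Points in Thin Orbits of Groups with a Transvection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a finitely generated group of integer $n\times n$ matrices, Zariski dense in the special linear or symplectic group. Suppose that $\G$ contains a transvection in the direction of a vector $x_0$ with non-zero coordinates.

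We find a Zariski dense set of points in the orbit $x_0\G$ whose coordinates, divided by those of $x_0$, are all prime. There is no hypothesis on the critical exponent or the spectral gap. For an arbitrary orbit of $\G$, we show that a primitive product of $n$ independent integer-valued affine forms has saturation number between $n$ and $4n$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Saturation in Thin Orbits}

Let $\Or=x_0\G\subset\Z^n$ be an orbit of a group of integer matrices, and let $F$ be a polynomial with integer values on $\Or$. The \emph{saturation number} $R(\Or,F)$ is the least $R$ such that the points where $F$ has at most $R$ prime factors, with multiplicity, are Zariski dense in $\Or$. We call the pair $(\Or,F)$ \emph{primitive} if, for every $q$, some value of $F$ on $\Or$ is coprime to $q$.

Saturation numbers are finite in great generality \cite{BGS,SGS}. When the Zariski closure of $\G$ is simple and simply connected, Bourgain, Gamburd and Sarnak \cite{BGS} conjecture that for a primitive pair, $R(\Or,F)$ is the number of irreducible factors of $F$ on the group. In other words, the factors should be simultaneously prime.

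For orbits of arithmetic groups, a number of cases are known \cite{GT,NS,HN,AW}. Much less is known when $\G$ is \emph{thin}, that is, of infinite index in the integer points of its Zariski closure. On thin orbits of Pythagorean triples with critical exponent $\delta$ very near $1$, Kontorovich and Oh \cite{KO} obtained $R\le14$, $25$ and $29$ for the hypotenuse, the area and the product of the sides. These bounds were lowered in \cite{BK2,HK,Eh}. A single linear form takes prime values on thin orbits in $\Z^2$ when $\delta$ is large enough \cite{BK1,Z}. Sarnak \cite{S} found tangent pairs of prime circles in Apollonian packings, using arithmetic Fuchsian subgroups of the Apollonian group.

Our purpose is to make $n$ forms simultaneously prime, for every $n$, with no assumption on the size of the group.

Throughout, $n\ge2$, and $\bG$ is either $\SL_n$ or the symplectic group of a non-degenerate integral alternating form on $\Z^n$. The group $\G<\bG(\Z)$ is finitely generated and Zariski dense in $\bG$, and acts on row vectors. All orbits are orbits of primitive vectors.

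\begin{Def}
A \emph{transvection} is a map
\[
x\mapsto x+\lambda(x)\xi,
\]
where $\xi\in\Z^n$ is primitive and $\lambda$ is a non-zero integral linear form with $\lambda(\xi)=0$. If this map lies in $\G$, we call $\xi$ a \emph{center} of $\G$.
\end{Def}

\emph{We assume from now on that $\G$ contains a transvection.} For $n=2$ this means that $\G$ has a cusp. In higher dimensions the standard examples are symplectic monodromy groups, for which the vanishing cycles give centers.

Our main result is Theorem \ref{thmMain}. Here is its simplest case.

\begin{thm}\label{thm:intro}
Let $x_0=(a_1,\dots,a_n)$ be a center of $\G$ with all $a_i\ne0$, and let $\Or=x_0\G$. Then the points of $\Or$ of the form
\[
(a_1p_1,\dots,a_np_n),\qquad p_1,\dots,p_n\text{ prime},
\]
are Zariski dense in affine $n$-space. For large $T$, the number of them of norm less than $T$ is $\gg T(\log T)^{-C}$, where $C$ depends only on $n$.
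\end{thm}

\begin{rmk}
Put $F(x)=\prod x_i/a_i$. Then $F(x_0)=1$, just as $xyz/60$ equals $1$ at $(3,4,5)$ in \cite{KO}. After passing to a congruence subgroup, each $x_i/a_i$ is integral on $\Or$. The theorem then gives
\[
R(\Or,F)=n,
\]
which is the conjectured value. The lower bound holds because $F$ can have fewer than $n$ prime factors only on the hyperplanes $x_i=\pm a_i$. The coordinates may be replaced by any $n$ independent linear forms; see \S\ref{sec:main}.
\end{rmk}

For a general orbit, and forms with no special normalization, we determine the order of magnitude of the saturation number. We write $\dot A$ for the linear part of an affine map $A$.

\begin{thm}\label{thm:4n}
Let $\Or$ be any orbit of $\G$. Let $A_1,\dots,A_n$ be affine forms which are integral on $\Or$ and have linearly independent linear parts. Put $F=A_1\cdots A_n$, and assume that $(\Or,F)$ is primitive. Then the points of $\Or$ at which each $A_i$ has at most four prime factors are Zariski dense. Hence
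\[
n\le R(\Or,F)\le4n.
\]
\end{thm}

For comparison, sieving along a single line in $\Or$ gives a bound of order $n\log n$ \cite{HB,M2}.

\begin{rmk}
Both the transvection and the independence of the forms are essential to our argument. It does not apply to Schottky groups without parabolics. Nor does it settle the conjectures of \cite{KO} on the area and the product of the sides, whose factors are algebraically dependent.
\end{rmk}

\subsection{A Translation Theorem}

We do not count points in $\Or$. Instead we show that $\Or$ contains a copy of every finite pattern allowed by congruences. Call a vector \emph{admissible} for $\Or$ if, for every $q$, it is congruent modulo $q$ to a point of $\Or$.

\begin{thm}\label{thm:trans}
Let $\Or$ be any orbit of $\G$, let $E\subset\Z^n$ be a finite set of admissible vectors, and let $W\ge1$. Then there is $\tau\in W\Z^n$ such that $\tau+E\subset\Or$.
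\end{thm}

We apply this to product sets $V_1\times\dots\times V_n$. To find a prime point in such a set, it is enough to find one prime in each factor.

\subsection{Primes in Blocks}

Let $\ell_j(t)=a_jt+h_j$, $1\le j\le K$, be pairwise non-proportional integer polynomials with $a_j\neq0$. A \emph{modulus} for them is a positive integer divisible by $K!$ and by every $a_j$, and coprime to every $h_j$.

\begin{thm}\label{thm:blocks}
For every $M\geq1$ there are $m\ge2$ and $C$ with the following property. Suppose that $K=mM$ such polynomials have a modulus $W$, and divide them into $M$ blocks of size $m$. For large $N$, each of the following holds for $\gg N(\log N)^{-C}$ multiples $t\in(N,2N]$ of $W$.
\begin{enumerate}
\item If all $a_j=1$, at least $M/50$ blocks contain an $\ell_j$ with $\ell_j(t)$ prime.
\item Every block contains an $\ell_j$ such that $\ell_j(t)$ has at most four prime factors.
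\end{enumerate}
\end{thm}

Both parts use the Maynard--Tao sieve \cite{M1,P}. Part (1) is in substance due to Banks, Freiberg and Maynard \cite{BFM}; see also Tao and Ziegler \cite{TZ}. We include a proof because our $W$ need not be square-free. Part (2) combines a second moment argument, like that of McGrath \cite{Mc} for sums of two squares, with weights of the kind used in \cite{HB}.

Part (1) does not say which blocks contain primes, so one product set is not enough. We therefore nest the product sets along a tree. The tree is arranged so that \emph{every} choice of one fiftieth of the blocks yields a prime point of the orbit.

\subsection{Organization of the Paper}

Section \ref{sec:back} contains preliminaries, examples and the main theorem. Theorem \ref{thm:trans} is proved in \S\ref{sec:trans}, and Theorem \ref{thm:blocks} in \S\ref{sec:blocks}. They are combined in \S\ref{sec:sat}. The Appendix evaluates the mean values needed for the sieve.

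\section{Background and More on Theorem \ref{thm:intro}}\label{sec:back}

Let $\cT$ be the set of pairs $(\xi,\lambda)$ whose transvection lies in $\G$, and fix $(\xi_0,\lambda_0)\in\cT$. Taking powers of a transvection shows that
\begin{equation}\label{line}
x\in\Or,\ (\xi,\lambda)\in\cT\quad\Longrightarrow\quad x+\lambda(x)\Z\,\xi\subset\Or.
\end{equation}

\subsection{Strong Approximation}

\begin{lem}\label{lem:SA}
There is an integer $\fB\ge1$ with the following properties.
\begin{enumerate}
\item For any orbit $\Or$, a primitive vector congruent modulo $\fB$ to a point of $\Or$ is admissible for $\Or$.
\item For $p\nmid\fB$, the group $\G$ is transitive on $\mathbb F_p^n\setminus\{0\}$, and $\lambda_0\not\equiv0\pmod p$.
\end{enumerate}
\end{lem}

\begin{proof}
By strong approximation \cite{MVW,No}, the closure $\overline\G$ of $\G$ in $\bG(\widehat\Z)$ is open. For almost all $p$, the group $\bG(\Z_p)$ is transitive on the primitive vectors of $\Z_p^n$. This gives (2).

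For every $p$, an open subgroup of $\bG(\Z_p)$ has open orbits on non-zero vectors, since the orbit maps are submersions. Thus the orbits of $\overline\G$ partition the compact set of primitive vectors in $\widehat\Z^n$ into relatively open sets. By compactness, this partition is determined by congruences to a single modulus. The closure of $\Or$ is one of these orbits, and (1) follows.
\end{proof}

\begin{lem}\label{lem:generic}
Let $p\nmid\fB$ be a prime. Let $y_1,\dots,y_k$ be integer vectors and $\psi_1,\dots,\psi_r$ integral linear forms, all non-zero modulo $p$, with $k+r<p$. For any polynomial $P\ne0$, there is $(\xi,\lambda)\in\cT$ such that $P(\xi)\neq0$ and $p$ divides none of the numbers $\lambda(y_i)$, $\psi_j(\xi)$.
\end{lem}

\begin{proof}
Conjugation by $\gamma\in\G$ takes $(\xi_0,\lambda_0)$ to the pair $\xi=\xi_0\gamma$, $\lambda(y)=\lambda_0(y\gamma^{-1})$. Choose $\gamma$ uniformly at random in the reduction of $\G$ modulo $p$. Each of $\xi_0\gamma$ and $y_i\gamma^{-1}$ is then uniform on the non-zero vectors, so each of the $k+r$ divisibilities has probability less than $1/p$. Hence some residue class of $\gamma$ avoids all of them.

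This class is a coset of a finite index subgroup of $\G$, so it is Zariski dense in the connected group $\bG$. As $\bG$ is transitive on non-zero vectors, the class contains a $\gamma$ with $P(\xi_0\gamma)\neq0$.
\end{proof}

\subsection{Some Thin Orbits}

\subsubsection{Example I: Free Groups}
Choose transvections in general position, with centers $\xi_1,\dots,\xi_r$ and $\lambda_i(\xi_j)\ne0$ for $i\ne j$, and enough of them to generate a Zariski dense group. Let $\G$ be generated by high powers of them. By ping-pong, $\G$ is free and $\xi_1\G$ lies in narrow cones about the lines $\R\xi_j$. This orbit contains no translate of a rank two lattice, so the Green--Tao theorem \cite{GT} cannot be applied inside it. Theorem \ref{thm:intro} holds however high the powers are.

\subsubsection{Example II: The Dwork Family}
The monodromy group of the Dwork family of quintic threefolds is generated by the companion matrices of $(X-1)^4$ and $X^4+X^3+X^2+X+1$. They act by
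\begin{align*}
xg_1&=(0,x_1,x_2,x_3)+x_4(-1,4,-6,4),\\
xg_2&=(0,x_1,x_2,x_3)-x_4(1,1,1,1).
\end{align*}
This group is Zariski dense in a symplectic group \cite{BH}, and it is thin \cite{BT}. We have $xg_1g_2^{-1}=x+5x_4\xi$ with $\xi=(1,-1,1,0)$, and $\xi g_2^3=(2,1,1,2)$. So the orbit $\Or=\xi\G$ of vanishing cycles has a Zariski dense set of points
\[
(2p_1,\,p_2,\,p_3,\,2p_4).
\]
Modulo $2$, the orbit consists of the five-element $g_2$-orbits of $(1,1,1,0)$ and $(1,0,0,1)$, and it omits $(1,1,1,1)$. Hence $\frac12x_1x_2x_3x_4$ is integral on the whole of $\Or$, and its saturation number is $4$ or $5$.

\subsubsection{Example III: Pythagorean Triples}
Parametrize triples by $(u^2-v^2,2uv,u^2+v^2)$. Let $\G<\SL_2(\Z)$ be non-elementary, with a parabolic element fixing $(u,v)=(2,1)$. This is the case, studied in \cite{K}, in which $(3,4,5)$ has a parabolic stabilizer. By Theorem \ref{thm:intro}, the triples in the orbit whose even leg is $4p_1p_2$ are Zariski dense in the cone. Theorem \ref{thmMain}, applied to $u-v$ and $(u+v)/3$, gives the same conclusion for odd legs $3p_1p_2$.

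\subsection{Statement of the Main Theorem}\label{sec:main}

\begin{thm}\label{thmMain}
Let $\Or$ be an orbit of $\G$, and let $A_1,\dots,A_n$ be rational affine forms with linearly independent linear parts. Assume that
\begin{enumerate}
\item[(i)] $\dot A_1(\xi)=\dots=\dot A_n(\xi)$ for some center $\xi$; and
\item[(ii)] for every $q$, there is a point of $\Or$ at which the $A_i$ take integer values that are coprime to $q$ and congruent to one another modulo $q$.
\end{enumerate}
Then for every polynomial $P\ne0$ and all large $T$,
\[
\#\{x\in\Or:\ \|x\|<T,\ P(x)\ne0,\ \text{all }A_i(x)\text{ prime}\}\gg\frac T{(\log T)^C},
\]
where $C$ depends only on $n$.
\end{thm}

Theorem \ref{thm:intro} is the case $A_i(x)=x_i/a_i$, in which the point $x_0$ verifies (ii). We note two other cases.

First, let $\Or=x_0\G$ be arbitrary, and let $\xi$ be a center with non-zero coordinates. The forms $1+(x_i-x_{0,i})/\xi_i$ satisfy both hypotheses.

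Second, suppose that some center $\xi$ is admissible for $\Or$. This is automatic if $\G$ is transitive on primitive vectors modulo every $q$. Let $L_1,\dots,L_n$ be any independent integral linear forms. Replacing $\xi$ by some $\xi\gamma$, we may assume that no $L_i(\xi)$ vanishes, and then the theorem applies to $A_i=L_i/L_i(\xi)$. So on a Zariski dense subset of $\Or$, the product $L_1\cdots L_n$ has at most $n$ prime factors outside a fixed finite set of primes. This is the form of saturation considered in \cite{SGS}.

\section{Translates of Finite Sets}\label{sec:trans}

\subsection{Removing Common Factors}

Let $Y\subset\Or$ be finite and $(\xi,\lambda)\in\cT$. By \eqref{line}, the set $Y$ remains in $\Or$ when it is translated by any multiple of
\begin{equation}\label{move}
\Big(\prod_{y\in Y}\lambda(y)\Big)\xi.
\end{equation}
We use these moves to make a list of integers coprime, treating one prime at a time. Resultants are used for a similar purpose in \cite[\S2]{SGS}.

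\begin{lem}\label{lem:coprime}
Let $Y\subset\Or$ be finite, and let $P\ne0$ be a polynomial. Let $\phi_1,\dots,\phi_r$ be pairwise non-proportional integral affine forms. Suppose that $\fB\mid q$, and that every prime $p\nmid q$ satisfies $p>|Y|+r$ and $\dot\phi_i\not\equiv0\pmod p$ for all $i$. Then there is $\sigma\in q\Z^n$ such that
\begin{enumerate}
\item $\sigma+Y\subset\Or$;
\item $P(\sigma)\phi_1(\sigma)\cdots\phi_r(\sigma)\ne0$;
\item no prime $p\nmid q$ divides $\phi_i(\sigma)$ for two different $i$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $P^*=P\phi_1\cdots\phi_r$. Lemma \ref{lem:generic}, with a large prime, gives $(\xi,\lambda)\in\cT$ such that $\lambda$ has no zero on $Y$ and the top degree part of $P^*$ does not vanish at $\xi$. Then $qs$ times the vector \eqref{move} satisfies (1) and (2) for all large integers $s$.

Given $\sigma\in q\Z^n$ satisfying (1) and (2), call a prime \emph{bad} if it violates (3). There are finitely many bad primes. It suffices to show that if $p$ is one of them, then we can remove it without creating another.

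Consider the polynomial
\[
\Delta(v)=\prod_{i<j}\big(\phi_i(\sigma)\dot\phi_j(v)-\phi_j(\sigma)\dot\phi_i(v)\big).
\]
If a factor vanished identically, we would have $\phi_i(\sigma)\phi_j=\phi_j(\sigma)\phi_i$, and the two forms would be proportional. So $\Delta\ne0$. By Lemma \ref{lem:generic}, choose $(\xi,\lambda)\in\cT$ with $\Delta(\xi)\ne0$, such that $p$ divides neither $L=\prod_y\lambda(\sigma+y)$ nor any $\dot\phi_i(\xi)$. Let $D$ be the prime-to-$p$ part of $\Delta(\xi)$.

Since $p>r$ and $p\nmid qLD$, there are infinitely many $s\in qLD\Z$ for which $p$ divides no $\phi_i(\sigma+s\xi)$. For all of these, $\sigma'=\sigma+s\xi$ satisfies (1). For all but finitely many, it also satisfies (2).

Now suppose that a prime $p'\ne p$ divides $\phi_i(\sigma')$ and $\phi_j(\sigma')$, with $i\ne j$. Then it divides
\[
\phi_i(\sigma')\dot\phi_j(\xi)-\phi_j(\sigma')\dot\phi_i(\xi)
=\phi_i(\sigma)\dot\phi_j(\xi)-\phi_j(\sigma)\dot\phi_i(\xi).
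\]
Thus $p'$ divides $D$, and hence $s$. So $p'$ already divided $\phi_i(\sigma)$ and $\phi_j(\sigma)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:trans}}

By Lemma \ref{lem:generic}, choose pairs $(\xi_j,\lambda_j)\in\cT$, $1\le j\le n$, such that the $\xi_j$ are linearly independent and, for each $j$, the integers $\lambda_j(e)$, $e\in E$, are non-zero and distinct. Let $q>2\max|\lambda_j(e)|$ be a common multiple of
\[
W,\qquad \fB,\qquad (2|E|)!,\qquad\text{and all }\lambda_j(e)^2.
\]
Each $e\in E$ is congruent modulo $q\det(\xi_1,\dots,\xi_n)$ to a point of $\Or$. Hence there are $b_{e,i}\in q\Z$ with $e-\sum_ib_{e,i}\xi_i\in\Or$.

We claim that for $0\le j\le n$ there is $\tau_j\in q\Z^n$ such that
\begin{equation}\label{induct}
\tau_j+e-\sum_{i>j}b_{e,i}\xi_i\in\Or\qquad\text{for all }e\in E.
\end{equation}
We may take $\tau_0=0$, and the case $j=n$ is the theorem.

Suppose that \eqref{induct} holds for $j-1$, and call its points $z_e$. Then $z_e\equiv e\pmod q$. The forms $\phi_e(\sigma)=\lambda_j(z_e+\sigma)$ have the same linear part and distinct constant terms, so no two are proportional. Apply Lemma \ref{lem:coprime} to these forms and to $Y=\{z_e\}$. We obtain $\sigma\in q\Z^n$ such that all $z_e+\sigma$ lie in $\Or$, and no prime $p\nmid q$ divides two of the integers $c_e=\lambda_j(z_e+\sigma)$.

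Since $c_e\equiv\lambda_j(e)\pmod q$ and $\lambda_j(e)^2\mid q$, we can write $c_e=\lambda_j(e)m_e$ with $m_e$ coprime to $q$. The $m_e$ are therefore pairwise coprime. By the Chinese remainder theorem, there is an integer $s$ with
\[
s\equiv0\pmod q,\qquad s\equiv-b_{e,j}\pmod{m_e}\quad(e\in E).
\]
Then $c_e$ divides $s+b_{e,j}$, and \eqref{line} gives
\[
z_e+\sigma+(s+b_{e,j})\xi_j\in\Or.
\]
This is \eqref{induct} with $\tau_j=\tau_{j-1}+\sigma+s\xi_j$. \qed

\section{Proof of the Block Theorem}\label{sec:blocks}

In this section we prove Theorem \ref{thm:blocks}. Both parts will hold for all sufficiently large $m$.

\subsection{Mean Values}

Put $w=\log\log\log N$, and let $W'$ be the least common multiple of $W$ and the primes up to $w$. Since $W$ is a modulus, there is a multiple $b$ of $W$ such that every $\ell_j(b)$ is coprime to $W'$. Set
\[
B=\frac{\varphi(W')}{W'}\log N,\qquad
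\E\,\Phi=B^K\,\frac{W'}N\sum_{\substack{N<t\le2N\\ t\equiv b\ (W')}}\Phi(t).
\]
For real $H\in C_c^\infty(\R)$, and for $U$ bounded, piecewise continuous and compactly supported, write
\[
S_H(x)=\sum_{d\mid x}\mu(d)H\Big(\frac{\log d}{\log N}\Big),\qquad
\omega_U(x)=\sum_{p\mid x}U\Big(\frac{\log p}{\log N}\Big).
\]
A \emph{weight of order $r\ge1$} is a product $\psi=S_{H_1}\cdots S_{H_r}\omega_{U_1}\cdots\omega_{U_k}$. Its \emph{length} is the sum of the upper endpoints of the supports of the $H_i$ and $U_i$ in $[0,\infty)$.

\begin{lem}\label{lem:means}
There are constants $c(\psi)$, depending only on $\psi$, such that for weights $\psi_1,\dots,\psi_K$ of total length less than $1$,
\begin{equation}\label{indep}
\lim_{N\to\infty}\E\prod_{j}\psi_j(\ell_j(t))=\prod_jc(\psi_j).
\end{equation}
They satisfy
\begin{align}
c(S_{H_1}S_{H_2})&=\int_0^\infty H_1'H_2',\label{c1}\\
c(S_H^2\,\omega_U)&=\int_0^\infty U(u)\int_0^\infty\big(H'(v)-H'(v+u)\big)^2\,dv\,\frac{du}u,\label{c2}\\
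c(\psi\,\omega_U)&\ll_\psi\int_0^\infty|U(u)|\,u^{r-1}\,du\qquad(\psi\text{ of order }r).\label{c3}
\end{align}
If all $a_j=1$, then \eqref{indep} remains true when one $\psi_j$ is the indicator function of the primes, with $c(\psi_j)=1$, provided the others have total length less than $1/2$.
\end{lem}

The proof is in the Appendix. We extend $c$ to linear combinations of weights. The case $K=1$ of \eqref{indep} shows that $c$ respects pointwise inequalities and the Cauchy--Schwarz inequality, as long as the lengths involved are less than $1$.

\subsection{The Maynard--Tao Weight}

Fix $\rho\ge1$, to be chosen in terms of $M$. There is a bounded function $g\ge0$, supported in an interval $[0,T_0]$, with
\[
\int g^2=1,\qquad\Big(\int g\Big)^2=\rho M,\qquad\int u\,g(u)^2\,du=\frac1{400}.
\]
Indeed, the ratio $(\int g)^2/\int ug^2$ equals $400\rho M$ for the function $1/u$ on $[1,e^{400\rho M}]$. This ratio is unchanged by dilation and by scalar multiplication, and these operations give the first two conditions.

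Put $\vep=T_0/K$ and $g_K(u)=K^{1/2}g(Ku)$. Then $g_K$ is a unit vector in $L^2[0,\vep]$, and
\[
\Big(\int g_K\Big)^2=\frac\rho m.
\]
Let $f_0=g_K^{\otimes K}$. The probability density $f_0^2$ describes $K$ independent variables in $[0,\vep]$ whose sum has mean $1/400$. By Hoeffding's inequality, the sum is at least $1/200$ with probability exponentially small in $K$. So for large $m$ there is a finite sum
\[
f=\sum_\alpha\phi_{\alpha,1}\otimes\dots\otimes\phi_{\alpha,K},\qquad\phi_{\alpha,j}\in C_c^\infty(0,\vep),
\]
such that $\|f-f_0\|_2\le K^{-10}$ and each term is supported in $\{\sum u_j<1/200\}$.

For $\phi\in C_c^\infty(0,\vep)$, let $[\phi]=S_H$, where $H(u)=\int_u^\infty\phi$ for $u\ge0$. Define
\[
\Lambda(t)=\sum_\alpha\prod_j[\phi_{\alpha,j}](\ell_j(t)).
\]
Let $\Lambda_j$ be the same sum with the $j$th factor replaced by the constant $\int\phi_{\alpha,j}$. Define $\Lambda_{jk}$ by making this replacement at both $j$ and $k$. Call an integer \emph{rough} if it has no prime factor $p\le N^\vep$. Then
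\begin{equation}\label{rough}
\Lambda(t)=\Lambda_j(t)\qquad\text{whenever $\ell_j(t)$ is rough.}
\end{equation}

Each limit computed below is the value at $(f,f)$ of a tensor product of bilinear forms on $L^2[0,\vep]$. By \eqref{c1}, all but at most two of these forms are the inner product. The remaining ones have norm $O(1)$. We may therefore evaluate the limits at $f_0$, with an error $O(K^{-10})$. We write $\E\,\Phi\approx v$ to mean $\lim_N\E\,\Phi=v+O(K^{-10})$. For example, $\E\Lambda^2\approx1$.

We have $\Lambda(t)\ll\prod_jd(|\ell_j(t)|)$, where $d$ is the divisor function. Hence $\sum_{N<t\le 2N}\Lambda(t)^4\ll N(\log N)^{O_K(1)}$. By Cauchy--Schwarz, a set $\mathcal S$ with $\E(1_{\mathcal S}\Lambda^2)\gg1$ contains $\gg N(\log N)^{-C}$ multiples of $W$ in $(N,2N]$. It is thus enough to show that each event in Theorem \ref{thm:blocks} has probability $\gg1$ when $t$ is weighted by $\Lambda(t)^2$.

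\subsection{Primes}

Take $\rho=1$, and let $\chi_j$ be the indicator that $\ell_j(t)$ is prime. Choose $H$ vanishing beyond $1/10$, with $H(0)=1$ and $\int_0^\infty(H')^2\le11$. By \eqref{rough} and Lemma \ref{lem:means},
\[
\E(\chi_j\Lambda^2)=\E(\chi_j\Lambda_j^2)\approx\frac1m.
\]
Similarly, for $j\ne k$,
\[
\E(\chi_j\chi_k\Lambda^2)\le\E\big(\chi_jS_H(\ell_k)^2\Lambda_{jk}^2\big)\approx\frac1{m^2}\int_0^\infty(H')^2.
\]
So for large $m$ and $N$, the number of primes in a given block has mean at least $0.9$ and second moment at most $13$. By Cauchy--Schwarz, it is positive with probability at least $0.06$. The proportion of blocks containing a prime therefore has mean at least $0.06$. It is at least $0.02$ with probability at least $0.04$, which proves part (1).

\subsection{Almost Primes}

Put $y=0.35$, $z=0.07$ and $U(u)=\max(0,1-u/y)$ for $u\geq0$. We use
\[
\theta=S_H^2\cdot(2-\omega_U),
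\]
where $H$ vanishes beyond $z$. Its terms have length at most $0.49$. If $\theta(x)>0$ and $0<|x|\ll N$, then the number of distinct primes dividing $x$ is at most
\begin{equation}\label{four}
\omega_U(x)+\frac{\log|x|}{y\log N}<2+\frac1{0.35}+o(1)<5.
\end{equation}

If $-H'$ were the indicator of $[0,z]$, then \eqref{c1} and \eqref{c2} would give
\[
c(\theta)=2z-\int_0^y\Big(1-\frac uy\Big)\min(u,z)\frac{du}u
=z\Big(2-\frac1{10}-\log5\Big)>0.
\]
Approximate this indicator on $[0,\infty)$ from below by smooth, non-negative, non-increasing functions. For these the inner integral in \eqref{c2} is at most $u$, so dominated convergence applies. We can thus fix a smooth $H$, once and for all, with $c(\theta)>0$.

Let $\omega_\vep(x)$ be the number of primes $p\le N^\vep$ dividing $x$, and assume $\vep<0.01$. By \eqref{c3},
\begin{equation}\label{small}
c(\theta^2\omega_\vep)\ll\vep^4,\qquad c\big(S_H^2(2+\omega_U)\,\omega_\vep\big)\ll\vep^2,
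\end{equation}
with absolute constants. Since $[\phi]=\int\phi$ on rough integers,
\[
\Big|\theta\cdot\Big([\phi]-\int\phi\Big)\Big|\le|\theta|\,\omega_\vep^{1/2}\,\big|[\phi]\big|+\Big|\int\phi\Big|\,|\theta|\,\omega_\vep.
\]
By Cauchy--Schwarz and \eqref{small}, the functional $\kappa(\phi)=c(\theta\cdot[\phi])$ therefore satisfies
\begin{equation}\label{kappa}
\kappa(\phi)=c(\theta)\int\phi+O(\vep^2\|\phi\|_2).
\end{equation}
In particular it extends boundedly to $L^2[0,\vep]$.

Write $\theta_j=\theta(\ell_j(t))$ and $\eta=\kappa(g_K)\int g_K$. For $j\neq k$, Lemma \ref{lem:means} gives
\begin{align*}
\E(\theta_j\Lambda_j\Lambda)&\approx\eta,&
\E(\theta_j\Lambda_j\,\theta_k\Lambda_k)&\approx\eta^2,\\
\E(\theta_j^2\Lambda_j^2)&\approx c(\theta^2)\frac\rho m,&
\E\big(\theta_j^2\,\omega_\vep(\ell_j)\Lambda_j^2\big)&\approx c(\theta^2\omega_\vep)\frac\rho m.
\end{align*}
The total length in each case is at most $0.99+\vep<1$.

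In what follows, $o(1)$ tends to zero when first $N\to\infty$ and then $m\to\infty$. Fix a block, and let $Z=\sum\theta_j\Lambda_j$, summed over that block. By \eqref{kappa} and the first three mean values,
\begin{equation}\label{var}
m\eta=c(\theta)\rho+o(1),\qquad\E(Z-m\eta\Lambda)^2\le c(\theta^2)\rho+o(1).
\end{equation}
Let $\mathcal B$ be the set of $t$ for which the block has no rough value $\ell_j(t)$ with $\theta_j>0$. On $\mathcal B$, the rough values contribute non-positively to $Z\Lambda$, by \eqref{rough}. Hence
\[
\E(1_{\mathcal B}Z\Lambda)\le\sum_j\Big(\E\big(\theta_j^2\,\omega_\vep(\ell_j)\Lambda_j^2\big)\,\E\Lambda^2\Big)^{1/2}=o(1),
\]
where we used \eqref{small} and $\vep=T_0/K$. Combining this with \eqref{var} and Cauchy--Schwarz, we get
\[
\E(1_{\mathcal B}\Lambda^2)\le\frac{c(\theta^2)^{1/2}}{c(\theta)\,\rho^{1/2}}+o(1).
\]

Choose $\rho$ so that the first term is less than $1/(2M)$. Then, with probability at least $1/3$, every block has a rough value with $\theta_j>0$. The $t$ for which some rough $\ell_j(t)$ is not square-free number $O(N^{1-\vep})$, and they are negligible because $\Lambda\ll N^{o(1)}$. Part (2) now follows from \eqref{four}. \qed

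\section{Proofs of the Saturation Theorems}\label{sec:sat}

\subsection{Product Sets of Lines}

Write $A=(A_1,\dots,A_n)$, an affine bijection of $\Q^n$. Fix $(\xi,\lambda)\in\cT$ with all $\dot A_i(\xi)\ne0$. Write $\dot A(\xi)=\alpha\mathbf a$, where $\alpha\in\Q$ and $\mathbf a=(a_1,\dots,a_n)$ is a primitive integer vector.

Given $K\ge2$, let $Q_0$ be a positive common multiple of
\begin{itemize}
\item $\fB$ and $(4K^n)!$;
\item the $a_i$, the numerator of $\alpha$, and the greatest common divisor of the coefficients of $\lambda$;
\item the denominators of all coefficients of $A$ and $A^{-1}$.
\end{itemize}
Put $Q=Q_0^2$. Under the hypotheses of either theorem, we may fix $x_*\in\Or$ such that the numbers $u_i=A_i(x_*)$ are integers coprime to $Q$.

Put $\beta=A_1(0)$. For a multiple $W$ of $Q$, call an integer $h$ \emph{$W$-good} if $h\ne\beta$ and
\[
h\not\equiv0,\beta\pmod p\qquad\text{for all primes }p\mid W\text{ with }p\nmid Q.
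\]
A $W$-good element of $u_i+Q\Z$ is coprime to $W$.

\begin{lem}\label{lem:product}
Let $P\ne0$ be a polynomial, and let $Q\mid W$. For $1\le i\le n$, let $V_i\subset u_i+Q\Z$ be a non-empty set of at most $K$ integers, all $W$-good. Then there are $\tau_1,\dots,\tau_n\in W\Z$ and a positive multiple $W^+$ of $W$ with the following properties. All elements of the sets $V_i+\tau_i$ are $W^+$-good, and every $h\in\prod_i(V_i+\tau_i)$ satisfies
\[
P(h)\neq0,\qquad h+W^+\Z\,\mathbf a\subset A(\Or).
\]
\end{lem}

\begin{proof}
We will translate the sets $V_i$ several times by multiples of $W$. This preserves the congruence conditions at the primes dividing $W$.

Only finitely many primes $p\nmid Q$ satisfy $h\equiv\beta\pmod p$ for some $h\in V_1$. They exceed $K$ and do not divide $W$. So we may translate $V_2$ in such a way that it avoids the class of $A_2(0)$ modulo each of them.

Now put $E=A^{-1}(V_1\times\dots\times V_n)$. Its elements are integer vectors congruent to $x_*$ modulo $Q_0$. None of them vanishes modulo a prime $p\nmid Q$, since its image would then be congruent to $A(0)$. They are therefore primitive, and admissible by Lemma \ref{lem:SA}. Theorem \ref{thm:trans} gives $\tau\in QW\Z^n$ with $\tau+E\subset\Or$, and we have $\dot A(\tau)\in W\Z^n$. After translating again, we may thus assume that
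\[
Y=A^{-1}(V_1\times\dots\times V_n)\subset\Or.
\]

Apply Lemma \ref{lem:coprime} with $q=QW$, with the polynomial $\prod_{y\in Y}P(A(y+\sigma))$, and with the distinct forms in the list
\[
\lambda(y+\sigma),\qquad Q\big(h+\dot A_i(\sigma)\big),\qquad Q\big(h-\beta+\dot A_i(\sigma)\big).
\]
Here $y\in Y$, $1\le i\le n$ and $h\in V_i$. The linear forms $\lambda,\dot A_1,\dots,\dot A_n$ are pairwise non-proportional, because the $\dot A_i$ are independent and $\lambda(\xi)=0\ne\dot A_i(\xi)$. So distinct forms in the list are non-proportional. Their linear parts are non-zero modulo every $p\nmid Q$. Finally, $|Y|+r\le2K^n+2nK\le4K^n$. Thus the hypotheses of the lemma hold.

With the resulting $\sigma$, translate $V_i$ by $\dot A_i(\sigma)\in W\Z$, and put
\[
W^+=W\prod_{y\in Y}|\lambda(y+\sigma)|.
\]
A prime dividing $W^+$ but not $W$ divides the value of a form of the first kind. It therefore divides no value of the other two kinds. These values are also non-zero, so the translated sets are $W^+$-good. The last assertion follows from \eqref{line}, since $W^+\in\alpha\lambda(y+\sigma)\Z$ for each $y$.
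\end{proof}

\subsection{Proof of Theorem \ref{thmMain}}

Take for $\xi$ the center in hypothesis (i), so that we may take $\mathbf a=\mathbf 1=(1,\dots,1)$. Put
\[
J=4n,\qquad M=n^J,\qquad K=mM,
\]
with $m$ given by Theorem \ref{thm:blocks}. By hypothesis (ii), we can choose $x_*$ so that all the $u_i$ lie in one class $u+Q\Z$. We use Lemma \ref{lem:product} with the polynomial
\[
\widetilde P(h)=P(A^{-1}h)\prod_{i<j}(h_i-h_j).
\]

We construct sets $V^{(j)}\subset u+Q\Z$ and multiples $W_j$ of $Q$, for $0\le j\le J$. The set $V^{(j)}$ will consist of $W_j$-good integers, divided into $n^j$ blocks of size $m$. Certain $n$-tuples of its elements will be called \emph{edges}.

Let $V^{(0)}$ be any $m$ integers in $u+Q\Z$ other than $\beta$. It is a single block with no edges, and $W_0=Q$. Given $V^{(j-1)}$, apply Lemma \ref{lem:product} with $W=W_{j-1}$ and $V_1=\dots=V_n=V^{(j-1)}$. Set $W_j=W^+$ and
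\[
V^{(j)}=(V^{(j-1)}+\tau_1)\cup\dots\cup(V^{(j-1)}+\tau_n).
\]
The $n$ copies are disjoint, because of the factors $h_i-h_j$ in $\widetilde P$. Each copy keeps its blocks and its edges. In addition, every element of $\prod_i(V^{(j-1)}+\tau_i)$ is declared to be an edge. Combinatorially, this is the familiar iterated blow-up of a single edge.

By induction, every edge $h$ of $V^{(j)}$ satisfies
\begin{equation}\label{edge}
h+W_j\Z\,\mathbf 1\subset A(\Or),\qquad\widetilde P\not\equiv0\text{ on }h+\Q\,\mathbf 1.
\end{equation}
For the new edges this is the lemma. The old edges have only been moved by elements of $W_{j-1}\Z\,\mathbf 1$, so it persists for them.

We claim that a subset of $V^{(j)}$ which contains no edge meets at most $(n-1)^j$ blocks. Such a subset must miss one of the $n$ copies of $V^{(j-1)}$ entirely, since one element from each copy would form an edge. By induction, it meets at most $(n-1)^{j-1}$ blocks in each of the other copies. This proves the claim.

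The polynomials $t+h$, for $h\in V^{(J)}$, have $W_J$ as a modulus. By Theorem \ref{thm:blocks}(1), there are $\gg N(\log N)^{-C}$ multiples $t\in(N,2N]$ of $W_J$ for which the set
\[
\{h\in V^{(J)}:\ t+h\text{ is prime}\}
\]
meets at least $M/50$ blocks. But
\[
(n-1)^J\le e^{-4}M<M/50,
\]
so this set contains an edge $h$. By \eqref{edge}, the point $x=A^{-1}(h+t\mathbf 1)$ lies in $\Or$, and all the $A_i(x)$ are prime.

There are finitely many edges. Hence $P(x)\ne0$ once $N$ is large, each $x$ arises from $O(1)$ values of $t$, and $\|x\|\ll N$. Taking $N$ to be a small constant multiple of $T$ gives the theorem. The exponent $C$ depends only on $M$, and so only on $n$. \qed

\subsection{Proof of Theorem \ref{thm:4n}}

By Lemma \ref{lem:generic}, there is a pair $(\xi,\lambda)\in\cT$ with all $\dot A_i(\xi)\ne0$. Take $M=n$ and $K=mn$ in Theorem \ref{thm:blocks}, and let $P\ne0$ be any polynomial. Let $V_i$ consist of $m$ integers in $u_i+Q\Z$ other than $\beta$. Apply Lemma \ref{lem:product} once, with $W=Q$ and the polynomial
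\[
P(A^{-1}h)\prod_{i<j}(a_jh_i-a_ih_j).
\]
The polynomials $a_it+h$, for $1\le i\le n$ and $h\in V_i+\tau_i$, are then pairwise non-proportional, and they have $W^+$ as a modulus. Divide them into blocks according to $i$.

By Theorem \ref{thm:blocks}(2), for infinitely many multiples $t$ of $W^+$ there is an $h\in\prod_i(V_i+\tau_i)$ such that each $a_it+h_i$ has at most four prime factors. The point $x=A^{-1}(h+t\mathbf a)$ lies in $\Or$, and $P(x)\ne0$ for large $t$. This proves Zariski density, and so $R\le4n$. Off the hyperplanes $A_i\in\{0,\pm1\}$, the value of $F$ has at least $n$ prime factors, so $R\ge n$. \qed

\appendix

\section{Proof of Lemma \ref{lem:means}}

We follow the Fourier method of \cite[Lemma 4.1]{P}, which treats products of two sums $S_H$ and contains the evaluation \eqref{c1}.

\subsection{The Euler Product}

For large $N$, every prime dividing some $\ell_j(t)$ exceeds $w$. Modulo such a prime, the $\ell_j$ have $K$ distinct roots. Expand the weights as divisor sums. Each term imposes conditions $q_j\mid\ell_j(t)$ with square-free $q_j$. These are soluble only when $q_1,\dots,q_K,W'$ are pairwise coprime, and then they have
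\[
\frac N{W'q_1\cdots q_K}+O(1)
\]
solutions. The errors are negligible, since the total length is less than $1$.

Suppose first that there are no factors $\omega_U$. Write each $H$ as
\[
H(u)=\int_\R\widetilde H(v)e^{-(1+iv)u}\,dv,
\]
with $\widetilde H$ rapidly decreasing. Let $s_{j,a}=1+iv_{j,a}$ be the variable attached to the $a$th factor of $\psi_j$, and put
\[
G_j(u)=\prod_a\big(1-e^{-s_{j,a}u}\big).
\]
The main term is the integral, against $\prod\widetilde H$, of
\begin{equation}\label{euler}
B^K\prod_{p>w}\Big(1+\frac1p\sum_j\Big(G_j\Big(\frac{\log p}{\log N}\Big)-1\Big)\Big).
\end{equation}
The product converges absolutely and is $(\log N)^{O(1)}$. We may therefore restrict to $|v_{j,a}|\le(\log N)^{1/2}$.

For a non-empty set $I$ of indices $a$, put $s_{j,I}=\sum_{a\in I}s_{j,a}$. The factor at $p$ in \eqref{euler} equals
\[
\big(1+O(p^{-2})\big)\prod_j\prod_{I\ne\emptyset}\big(1-p^{-1-s_{j,I}/\log N}\big)^{(-1)^{|I|+1}}.
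\]
In our range, the pole of the zeta function gives
\[
\prod_{p>w}\big(1-p^{-1-s/\log N}\big)=(1+o(1))\frac sB.
\]
Since $\sum_{I\ne\emptyset}(-1)^{|I|+1}=1$, the expression \eqref{euler} is
\[
(1+o(1))\prod_j\prod_{I\ne\emptyset}s_{j,I}^{\,(-1)^{|I|+1}}.
\]
This has polynomial growth and factors over $j$. Integration gives \eqref{indep}.

\subsection{Sums over Primes}

Each factor $\omega_U$ of $\psi_j$ specifies a prime $p\mid\ell_j(t)$. Group the terms according to which of the specified primes coincide. Primes attached to different $j$ cannot coincide. Each distinct prime $p=N^u$ attached to $j$ multiplies \eqref{euler} by
\[
\big(1+O(1/w)\big)\frac{G_j(u)}p
\]
and by the relevant values $U(u)$.

If $\psi_j$ has order $r$, then $|G_j(u)|\le u^r\prod_a|s_{j,a}|$. So the sums over the specified primes are bounded by a polynomial in the $v_{j,a}$, uniformly in $N$. The requirement that they be distinct can be dropped, because $\sum_{p>w}p^{-2}\to0$. By Mertens' theorem, each sum tends to the corresponding integral against $G_j(u)\,du/u$. Dominated convergence now gives \eqref{indep} in general, and the bound for $G_j$ gives \eqref{c3}. Multiplying $\widetilde H(v)$ by $1-e^{-(1+iv)u}$ replaces $H$ by $H-H(\cdot+u)$, so \eqref{c2} follows from \eqref{c1}.

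\subsection{One Prime Value}

Finally, suppose that $\ell_1(t)=t+h_1$ is required to be prime. The conditions $t\equiv b\pmod{W'}$ and $q_j\mid\ell_j(t)$, $j\geq2$, place it in a reduced class modulo $W'q_2\cdots q_K$. These moduli are at most $N^{1/2-\delta_0}$ for some $\delta_0>0$, and each occurs a divisor-bounded number of times. By the Bombieri--Vinogradov theorem, we may replace the count of $t$ by
\[
\frac{\pi(2N)-\pi(N)}{\varphi(W')\varphi(q_2)\cdots\varphi(q_K)}.
\]
Here $(\pi(2N)-\pi(N))/\varphi(W')\sim N/(W'B)$. The computation above then applies to the other $K-1$ polynomials, with $1/(p-1)$ in place of $1/p$. This changes the local factors only by $1+O(p^{-2})$, and the lemma follows. \qed

\end{document}
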